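\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\pen}{\mathsf p}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Inf}{\mathsf I}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\mathrm d}

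\begin{document}

\title{A self-similar directed landscape in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical $2d$ Stochastic Heat Flow describes planar growth as it leaves weak coupling. At larger scales, such growth is predicted to be governed by a strong-coupling fixed point, the $2+1$ dimensional analogue of the directed landscape. We prove that the zero-temperature renormalization map in $2+1$ dimensions has a non-trivial fixed point. It is a continuous random directed metric on $\R\times\R^2$. Its heights, measured from their spatial average, have stationary independent increments and are Galilean and rotation invariant. They are exactly self-similar under a discrete group of dilations, with fluctuation exponent $\chi\in(0,1/2]$ and spatial exponent $\xi=(1+\chi)/2>1/2$. In every spatially ergodic component, dependence decays at a Gaussian rate. We also find the order of the upper tail and of the exponential moments. Ergodicity, uniqueness and convergence of microscopic models are left open. The construction uses the Schauder--Tychonoff theorem. The main step is to exclude the trivial fixed point, by showing that the past or the future of the noise carries much information about the position of a geodesic at every scale.
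\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The planar stochastic heat equation with white noise $\dot W$,
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\Delta Z+\beta\dot WZ,\qquad t>0,\ x\in\R^2,
\end{equation}
poses two problems. One concerns small scales, where the equation has to be given a meaning. The other concerns large scales, where $\log Z$ should show the universal behavior predicted by Kardar, Parisi and Zhang \cite{KPZ}.

The first problem is now well understood. Caravenna, Sun and Zygouras \cite{CSZ} constructed the critical $2d$ Stochastic Heat Flow (SHF), and its renormalized logarithm was constructed in \cite{2DKPZ}. The moments of the SHF are finite \cite{GQT}, and Ganguly and Nam \cite{GN} proved that they grow at least doubly exponentially. Nearly matching upper bounds followed in \cite{LW}, and Frank and Seiringer \cite{FS} found the exact exponential rate for the energy of the associated Bose gas.

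The paper \cite{GN}, which is our starting point, notes how little is known beyond the critical window. By the scaling covariance of the SHF, passing beyond that window amounts to letting time tend to infinity. Local extinction and the order of the free energy in this regime have since been established \cite{BCT,BN}. The fluctuations are expected to be of order $t^\chi$ over distances $t^\xi$, with $\chi=2\xi-1$, and simulations give $\chi\approx0.24$ \cite{KO}. On these scales integrals over paths become maxima. The rescaled logarithm of the fundamental solution should therefore approach a random function $\cL$ with
\begin{equation}\label{comp}
\cL(s,x;t,y)=\max_{z\in\R^2}\big[\cL(s,x;r,z)+\cL(r,z;t,y)\big],\qquad s<r<t.
\end{equation}
Its law should be fixed by the map that composes independent copies, recenters and rescales. This map was formulated in one space dimension in \cite{CQR} and \cite[Section 8]{BK}. There, exact formulas led to the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}.

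No such formulas are available in the plane. Heavy-tailed weights do give self-similar limits \cite{HM}, but these are discontinuous and belong to other universality classes. To our knowledge, no continuous fixed point with short-range dependence has been constructed in two or more space dimensions.

\subsection{Results}
As is customary for interfaces, we measure heights from their spatial average. Set
\begin{equation}\label{defH}
\begin{split}
\bar V(s,t)&=\lim_{\rho\to\infty}\frac1{\pi\rho^2}\int_{|x|\le\rho}\cL(s,x;t,x)\,\dd x,\\
\cH(s,x;t,y)&=\cL(s,x;t,y)+\frac{|y-x|^2}{2(t-s)}-\bar V(s,t).
\end{split}
\end{equation}
Subtracting $\bar V$ changes neither the maximizers in \eqref{comp} nor any spatial height difference.

\begin{theorem}\label{main}
For every sufficiently large integer $b$ there are $\chi\in(0,\frac12]$ and a random continuous function $\cL(s,x;t,y)$, for real $s<t$ and $x,y\in\R^2$, which satisfies \eqref{comp}. The limit in \eqref{defH} exists almost surely, and with $\xi=(1+\chi)/2$ the following hold.
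\begin{enumerate}
\item[(i)] The law of $\cH$ is invariant under time shifts. Its restrictions to time intervals with disjoint interiors are independent.
\item[(ii)] The law of $\cH$ is invariant under $(t,x)\mapsto(t,Ox+z+vt)$, for every orthogonal matrix $O$ and all $z,v\in\R^2$.
\item[(iii)] As random functions, $\cH(bs,b^\xi x;bt,b^\xi y)\overset{d}{=}b^\chi\,\cH(s,x;t,y)$.
\item[(iv)] For some $c,C>0$ and all $t>0$, we have $ct^{2\chi}\le\E\,\cH(0,0;t,0)^2\le Ct^{2\chi}$.
\item[(v)] Let $\cE$ be the $\sigma$-field of events invariant under spatial translations. There is a finite $\cE$-measurable $M$ with the following property. Let $A_1,A_2\subset\{|x|\le\rho\}$ be compact convex sets at distance $r$. Given $\cE$, the joint law of the restrictions of $\cL$ to endpoints in $[0,1]\times A_1$ and to endpoints in $[0,1]\times A_2$ is within total variation distance $M(1+\rho)e^{-r^2/M}$ of the product of its marginals.
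\end{enumerate}
\end{theorem}

Our second result answers for this object the questions that \cite{GN} studies for the SHF.

\begin{theorem}\label{tail}
Let $X=\cH(0,0;1,0)$. There are $c,C>0$ such that for all large $p$ and $r$,
\[
cp^{1/\chi}\le\log\E e^{pX}\le Cp^{1/\chi},\qquad
cr^{1/(1-\chi)}\le-\log\P(X>r)\le Cr^{1/(1-\chi)}.
\]
\end{theorem}

For $\chi=1/3$ these would be the familiar one-dimensional powers $p^3$ and $r^{3/2}$.

\begin{remark}
Theorem \ref{main} falls short of the conjectured picture in three ways. First, we do not prove that $\cE$ is trivial. Thus $\cL$ may be a mixture of short-range landscapes whose laws vary in time. Second, (iii) gives invariance only under powers of $b$. Third, we prove neither uniqueness nor convergence of the SHF to $\cL$, and our $\chi$ could in principle depend on $b$.
\end{remark}

\section{Preliminaries and key ideas}\label{sec:pre}

Throughout, $b$ is a large integer, $q=\log b$ and $\kappa=1/q$. Until the end of Section \ref{sec:non}, the constants $c,C$ do not depend on $b$ unless a subscript says so. For $u=(s,x;t,y)$ put $k(u)=|y-x|^2/(t-s)$. If $z_0$ is the position at time $r$ of the straight line joining the endpoints of $u$, then
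\begin{equation}\label{excess}
k(s,x;r,z)+k(r,z;t,y)\ge k(u)+4|z-z_0|^2/(t-s),
\end{equation}
with equality at $z=z_0$.

A \emph{landscape} on a compact time interval is a function $\cL=V-k/2$ that satisfies \eqref{comp} and
\[
\Lambda:=\sup_u\frac{|V(u)|}{(t-s)^{\kappa/2}(1+|x|+|y|)^{3/2}}<\infty.
\]
The \emph{free} landscape is $V=0$. We use four operations on landscapes.
\begin{itemize}
\item A \emph{shear} replaces $V$ by $V(s,x+z+vs;t,y+z+vt)$.
\item A \emph{dilation} multiplies heights by $\alpha$, times by $\tau$ and distances by $\sqrt{\alpha\tau}$.
\item A \emph{drift} adds a multiple of $t-s$ to $V$.
\item \emph{Concatenation} joins landscapes on adjacent intervals by \eqref{comp}.
\end{itemize}

\begin{lemma}\label{det}
On a given interval, the landscapes with $\Lambda\le\Lambda_0$ are continuous and form a compact set for locally uniform convergence. Their maximizers in \eqref{comp} are bounded in terms of $\Lambda_0,x,y$. Concatenations of two such landscapes have bounded $\Lambda$. They depend continuously on the two landscapes and on the lengths used, also when one length tends to zero.
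\end{lemma}

A \emph{medium} is the law of a random landscape that is invariant under shears and orthogonal maps, and whose restrictions to intervals with disjoint interiors are independent. The time interval is $[0,1]$ unless stated otherwise. Media are concatenated using independent samples.

To measure the size of a function $V$ on $[0,1]$, let
\begin{align*}
\pen(u)&=\tfrac14k(u)+\tfrac14|x|^2,& S&=\sup_u\big[|V(u)|-\pen(u)\big],\\
\pen^*(u)&=\tfrac14k(u)-\tfrac18|y-x|^2+\tfrac1{16}|x|^2,& S^*&=\sup_u\big[|V(u)|-\pen^*(u)\big].
\end{align*}
Then $0\le S\le S^*$. For an interval $I$, define $S_I$ in the same way as $S$, with times in $I$ and with $|x|^2/|I|$ in place of $|x|^2$. It increases with $I$, and a dilation multiplies it by $\alpha$. For a medium $\mu$ put
\[
\sigma(\mu)=\|S\|_{L^q(\mu)},\qquad\|\mu\|=\sup_{I\subset[0,1]}|I|^{-\kappa}\|S_I\|_{L^q(\mu)}.
\]

Our basic medium is the inviscid Hamilton--Jacobi equation with smooth forcing; see \cite{BK}. Let $\phi\ge0$ be smooth, radial, non-zero and supported in $\{|x|\le1/2\}$, and let $\Gamma=\phi*\phi$. Let $W$ be the centered Gaussian field with covariance $\min(s,t)\Gamma(x-y)$. Put
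\begin{equation}\label{gauss}
\cL(u)=\max_{\gamma(s)=x,\ \gamma(t)=y}\Big[\int_s^tW(\dd r,\gamma(r))-\frac12\int_s^t|\dot\gamma|^2\Big].
\end{equation}

\begin{lemma}\label{base}
The law $\zeta$ of \eqref{gauss} is a medium, and for every $I\subset[0,1]$,
\[
\Big\|\sup_{u:\ s,t\in I}\big[|V(u)|-\tfrac14k(u)-\tfrac14|I|^{1/2}|x|^2\big]\Big\|_q\le C_{b,\phi}|I|^{1/2}.
\]
\end{lemma}

Dilating heights by a small factor only changes $\phi$, so we fix $\phi$ with $\|\zeta\|\le1$. A medium is \emph{elementary} if it is a finite concatenation of pieces of $\zeta$, each with a deterministic drift and a dilation that does not increase distances.

We use Ehrhard's inequality \cite{Ehr} in the following form. A finite supremum $F$ of countably many affine functions of a Gaussian process satisfies
\begin{equation}\label{ehr}
F\overset d=\psi(N),\qquad\psi\text{ convex and non-decreasing},\quad N\text{ standard normal}.
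\end{equation}
This property survives convergence in law, since quantile functions converge. Its use for concentration is due to Paouris and Valettas \cite{PV}. A related convexity was applied to the SHF in \cite{LX,2DKPZ}.

\begin{lemma}\label{conc}
Suppose that \eqref{ehr} holds and that $\P(|F|>r)\le b^{-r}$ for $r\ge1$. Then $\E e^{\theta q(F-\E F)}\le Ce^{C\theta^2q}$ for $0<\theta\le c$.
\end{lemma}

\begin{proof}
We have $\psi(0)\ge-1$. For $t\ge0$, the bound $\P(N>t)\ge e^{-t^2}/4$ gives $\psi(t)\le1+t^2/q$. Convexity on $[0,\sqrt q]$ then yields $\psi(t)-\psi(0)\le3|t|/\sqrt q+3t^2/q$ for all $t$. Also $\E F\ge\psi(0)$ by Jensen's inequality. Now integrate against the normal law.
\end{proof}

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. A $\Z^d$-valued $Y$ has $\Ent(Y)\le d\log(1+\E|Y|)+C_d$. If each $G(y)$ is $\cF$-measurable, the entropy inequality gives
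\begin{equation}\label{DV}
\E G(Y)\le\Inf(\cF;Y)+\sup_y\log\E e^{G(y)}.
\end{equation}

\subsection{Key idea}
We concatenate $b$ independent media, insert a short piece of $\zeta$ of duration $\e$, and rescale. On a suitable compact convex set of random media, this map has a fixed point. Self-similar profiles of coagulation equations have been found by such topological arguments \cite{EMR}. The danger is that the fixed point becomes free as $\e\to0$. In that case heights would grow by a bounded factor $a$ when time is multiplied by the huge factor $b$.

To exclude this we bound the variance from below, in the manner of \cite{WA,NP}. At depth $n$ there are $b^n$ inserted pieces, each with variance of order $a^{-2n}$. In each of them the geodesic may visit about $(ab)^n$ squares. This gives only $a^{-3n}$, but the powers of $b$ cancel. This cancellation is the marginality of dimension two, which also underlies the SHF.

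Any gain of a power $b^{\delta n}$ therefore gives a contradiction. We obtain it by predicting the geodesic from one side in time. Rare high spikes force the optimum above the value available at any prescribed place. Hence the optimal weight from the past, or from the future, is unusually large at the geodesic. By Lemma \ref{conc}, this happens only on a polynomially small fraction of the squares.

\subsection{Organization of the article}
Section \ref{sec:size} proves tail and compactness estimates. Section \ref{sec:RG} defines the renormalization map, and Section \ref{sec:non} excludes the free limit. Theorems \ref{main} and \ref{tail} are proved in Sections \ref{sec:main} and \ref{sec:tail}. Lemmas \ref{det} and \ref{base} are proved in the Appendix.

\section{Size estimates for media}\label{sec:size}

The first estimate adapts the argument of Hoffmann-J{\o}rgensen \cite{HJ}. We need it for differences of two landscapes. With $u,u'$ ranging over pairs having the same times $s<t$, let
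\begin{equation}\label{defZ}
Z=\sup\big[V(u)-V'(u')-\pen(u)-\pen(u')\big],
\end{equation}
and define $Z^*$ in the same way using $\pen^*$.

\begin{lemma}\label{HJ}
Let $(\cL,\cL')$ be a random pair of landscapes on $[0,1]$ whose law is invariant under shearing either one. Suppose that the families $\{V(u)-V'(u')\}$ on intervals with disjoint interiors are independent. If $\sigma>0$ and $\P(Z>\sigma)\le1/b$, then $\P(Z^*>Cr\sigma)\le b^{-r}$ for $r\ge1$.
\end{lemma}

\begin{proof}
Dilate so that $\sigma=1$. Put $d=|y-x|+|y'-x'|$ and
\[
G=V(u)-V'(u')-\tfrac14k(u)-\tfrac14k(u')+d.
\]
Call $w\in\Z^4$ \emph{bad} on an interval if $G>22$ for some pair in that interval with $|(x,x')-w|\le1$. In a frame moving with velocity $v$, the quantity $k(u)$ becomes at most
\begin{equation}\label{frame}
k(u)-2v\cdot(y-x)+|v|^2.
\end{equation}
If $|x|\le1$, one of the velocities $\pm4e_1,\pm4e_2$ thus turns $\pen(u)$ into at most $\frac14k(u)-|y-x|+\frac{41}4$. Applying this to both landscapes shows that $w$ is bad on $[0,1]$ with probability at most $16/b$.

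Let $Z_1=\sup\{G-d:|(x,x')|\le1\}$, and suppose $Z_1>r$. Choose a pair with dyadic times and $G-d>r$. On a fine dyadic mesh, follow a maximizing chain for $\cL(u)$ and the straight line for $u'$. Along these two chains, both $G-d$ and $d$ are subadditive. If the mesh is fine enough, each step has $G\le1$. Indeed, the chains stay bounded, $\Lambda<\infty$, and $|y-x|-k/4\le t-s$.

Cut the chains each time the value of $G$ since the previous cut exceeds $22$. If there are $n$ cuts, then $23(n+1)\ge r+\sum_id_i$, where $d_i$ are the displacements of the pieces. The lattice points nearest to the starting points of the pieces therefore form one of at most $C^n$ sequences, and they are bad on consecutive intervals. For a fixed mesh and sequence this has probability at most $(16/b)^n$, by stopping at the first time each point becomes bad. These events increase when the mesh is refined. Summing over $n$ gives $\P(Z_1>r)\le b^{-cr}$ for $r\ge C$.

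Finally, let $Z_1(z,v)$ denote $Z_1$ after the shear $(z,v)\in\Z^4\times\Z^4$. Take $v$ nearest to $(y-x,y'-x')$ and $z$ nearest to $(x,x')-vs$. Then \eqref{frame} gives
\[
Z^*\le C+\sup_{z,v}\big[Z_1(z,v)-c|z|^2-c|v|^2\big].
\]
A union bound concludes the proof.
\end{proof}

By Markov's inequality, $\mu(S>e\sigma(\mu))\le1/b$. Pairing $\mu$ with the free landscape, in both orders, we get
\begin{equation}\label{qtail}
\mu\big(S^*>Cr\sigma(\mu)\big)\le b^{-r},\qquad r\ge1.
\end{equation}

\begin{lemma}\label{compact}
Let $\cM_R=\{\mu:\|\mu\|\le R\}$. For $\mu\in\cM_R$ and $r\ge1$, with probability at least $1-e^{-r}$,
\begin{equation}\label{holder}
|V(u)|\le C_{b,R}(t-s)^{\kappa/2}\big(r+\log(2+|x|+|y|)\big)\quad\text{for all }u.
\end{equation}
The set $\cM_R$ is weakly compact, and $\sigma$ is continuous on it.
\end{lemma}

\begin{proof}
If $2^{-j-1}<t-s\le2^{-j}$, then $[s,t]$ lies in one of the intervals $I=[i2^{-j},(i+2)2^{-j}]\cap[0,1]$, $0\le i<2^j$. Some shear with $z,v\in2^{-j}\Z^2$ and $|z|+|v|\le C2^j(1+|x|+|y|)$ brings both endpoints within $C2^{-j}$ of the origin. Hence $|V(u)|\le S_I(z,v)+C2^{-j}$. By \eqref{qtail} and a union bound, with the stated probability
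\[
S_I(z,v)\le CR2^{-j\kappa}\big(r+j+\log(2+|z|+|v|)\big)
\]
for all these choices. This proves \eqref{holder}.

Tightness follows from Lemma \ref{det}, and the defining properties of a medium pass to weak limits. Each $S_I$ is continuous on $\{\Lambda\le\Lambda_0\}$: distant endpoints do not contribute to it, and short intervals contribute uniformly little. By \eqref{qtail}, its $q$th power is uniformly integrable over $\cM_R$. So $\cM_R$ is closed and $\sigma$ is continuous.
\end{proof}

\begin{lemma}\label{concat}
Take $n\le b+1$ media on intervals of the same length, and let $\sigma_i$ be the $L^q$ norm of the size of the $i$th on its whole interval. Concatenate one piece of each, to get a medium on an interval $I$. Then $\|S_I\|_q\le C\sum_i\sigma_i$.
\end{lemma}

\begin{proof}
Let the common length be one, so that $|I|\le n$. For $z\in\Z^2$, let $S_i^*(z)$ be $S^*$ for the $i$th medium after translation by $\sqrt{\sigma_i}z$. By \eqref{qtail},
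\[
Y_i=2\sigma_i+\sup_z\big[S_i^*(z)-\sigma_i|z|^2/(100n^2)\big]
\]
satisfies $\P(Y_i>Cr\sigma_i)\le Cn^2b^{-r}$. Thus $\|Y_i\|_q\le C\sigma_i$. On the $i$th piece,
\[
|V(u)|\le Y_i+\tfrac14k(u)-\tfrac18|y-x|^2+|x|^2/(50n^2).
\]
Along any chain $x_0,x_1,\dots$ through the pieces we have $|x_j|^2\le2|x_0|^2+2n\sum_i|x_i-x_{i-1}|^2$. So the last two terms add up to at most $|x_0|^2/(25n)$. Use a maximizing chain and \eqref{excess} for the upper bound on $V$, and the straight line for the lower bound. This gives $S_I\le\sum_iY_i$.
\end{proof}

\section{The renormalization map}\label{sec:RG}

Let $\cK$ be the weak closure of the set of finitely supported probability measures $\Pi$ on elementary media with
\begin{equation}\label{ball}
\int\|\mu\|^q\,\Pi(\dd\mu)\le1.
\end{equation}
It is non-empty and convex. By Lemma \ref{compact} it is compact, and \eqref{ball} holds throughout $\cK$. The function $\mathfrak s(\Pi)=\|\sigma\|_{L^{q/2}(\Pi)}$ is continuous on $\cK$, by uniform integrability.

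Let $\Pi\in\cK$. By Skorokhod's representation and Fatou's lemma,
\begin{equation}\label{approx}
\Pi\text{-almost every }\mu\text{ is a limit of elementary media of bounded norm.}
\end{equation}
In an elementary medium, $V(u)$ is a supremum of affine functions of the noise. So under any $\mu$ as in \eqref{approx}, property \eqref{ehr} holds for every finite $F=\sup_u[V(u)+\eta(u)]$ in which the times are fixed, the endpoints are bounded and $\eta$ is deterministic.

Fix $\e\in[0,1]$ and put $B=b+\e$. Given $\mu_1,\dots,\mu_b$, concatenate
\[
\mu_1,\quad\zeta|_{[0,\e]},\quad\mu_2,\ \dots,\ \mu_b.
\]
Dilate $[0,B]$ to $[0,1]$ without changing heights, and add the drift that makes $V(0,0;1,0)$ have mean zero. Call the resulting medium $\tilde\mu$.

An interval of original length at most one meets at most three pieces. We apply Lemma \ref{concat} to such intervals and to $[0,B]$, which controls the longer intervals and the drift. Since $B^\kappa\le3$, we obtain
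\[
\|\tilde\mu\|\le C\Big(1+\max_i\|\mu_i\|+\sum_i\sigma(\mu_i)\Big).
\]
Now let the $\mu_i$ be independent with law $\Pi\in\cK$. The maximum has $L^q$ norm at most $b^{1/q}=e$. The sum is at most that maximum plus $b\sigma_{(2)}$, where $\sigma_{(2)}$ is the second largest term. Moreover $\E\sigma_{(2)}^q\le\sum_{i\ne j}\E[\sigma(\mu_i)\sigma(\mu_j)]^{q/2}\le b^2\mathfrak s(\Pi)^q$. So there is an absolute constant $a_0\ge2$ such that
\begin{equation}\label{defa}
\big(\E\|\tilde\mu\|^q\big)^{1/q}\le a(\Pi):=a_0\big(1+b\,\mathfrak s(\Pi)\big).
\end{equation}

Define $T_\e\Pi$ to be the law of $\tilde\mu$ after dilating heights by $1/a(\Pi)$, with times unchanged. By Lemmas \ref{det} and \ref{compact}, $\tilde\mu$ is continuous on $[0,1]\times\cM_R^b$. Since $\Pi(\cM_R)\ge1-R^{-q}$, the map $(\e,\Pi)\mapsto T_\e\Pi$ is continuous. By \eqref{defa}, $T_\e$ preserves the finitely supported measures used to define $\cK$, and hence $\cK$ itself.

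The Schauder--Tychonoff theorem states that a continuous self-map of a non-empty compact convex set in a Hausdorff locally convex space has a fixed point. So for each $\e$ we may choose $\Pi_\e\in\cK$ with $T_\e\Pi_\e=\Pi_\e$.

\begin{proposition}\label{key}
If $b$ is large enough, then $\liminf_{\e\downarrow0}\mathfrak s(\Pi_\e)>0$.
\end{proposition}

\section{Non-degeneracy of the fixed point}\label{sec:non}

\subsection{The tree of copies}
Let $\Pi$ be fixed by $T_\e$, and write $a=a(\Pi)$. The fixed point equation divides $[0,1]$ into $b$ \emph{copies} of length $1/B$ and one Gaussian \emph{block}. Each copy is divided in the same way. Let $\cD_n$ be the set of the $b^n$ copies of level $n$. They have duration $B^{-n}$, height scale $a^{-n}$ and length scale $\ell_n=(aB)^{-n/2}$.

We realize this structure down to a finite depth, greater than all levels under discussion. For each deepest copy, independently sample a medium from $\Pi$ and then a landscape from that medium. Sample independent noises for the blocks. The rule of Section \ref{sec:RG} assigns to every copy $I$ a pair $(\mu_I,\cL_I)$ with law $\Pi(\dd\mu)\mu(\dd\cL)$. We write $(\mu,\cL)$ for the pair of $[0,1]$. On $I$, the landscape $\cL$ is a dilate of $\cL_I$ plus a drift determined by the media.

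Let $\cE$ be generated by all the media. Let $\cF_I$, $\cF_I^-$ and $\cF_I^+$ be generated by the variables sampled inside $I$, before $I$ and after $I$, respectively. Put
\[
\bar V(s,t)=\E[V(u)\mid\cE],\qquad\cH(u)=V(u)-\bar V(s,t).
\]
By shear invariance $\bar V$ does not depend on $x,y$. Drifts cancel in $\cH$. So the restrictions of $\cH$ to the copies in $\cD_n$ are independent, and each is a dilate of $\cH$ in law. From now on $S^*$ means $S^*(\cH)$.

The composition law and \eqref{excess} give
\begin{equation}\label{defect}
0\le\bar V(s,t)-\bar V(s,r)-\bar V(r,t)\le2\,\E[S^*\mid\cE].
\end{equation}
In particular $\cH-k/2$ is subadditive along maximizing chains. Combining this with $|\cH|\le S^*+\pen^*$ and \eqref{excess}, we see that every maximizer in \eqref{comp} satisfies
\begin{equation}\label{wander}
|z|^2\le C\big(S^*+|x|^2+|y|^2\big).
\end{equation}

Let $\cL'$ be a second sample from $\mu$, conditionally independent of $\cL$, and define $Z$ by \eqref{defZ}. Then $\E Z\le2\mathfrak s(\Pi)$. Suppose that $\E Z>0$, which holds if $\e>0$ because the block is random. We dilate heights by $\lambda=1/\E Z$, so that from now on $\E Z=1$.

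\begin{lemma}\label{expmom}
We have $\E e^{c_1qS^*}\le b$, where $c_1>0$ depends only on an upper bound for $a$.
\end{lemma}

\begin{proof}
The variable $Z$ dominates its $b$ analogues on $\cD_1$, which are independent and have the law of $Z/a$. So $\P(Z\le2a)^b\ge\P(Z\le2)\ge1/2$, and $\P(Z>2a)\le1/b$.

Drifts cancel in $V-V'$. By taking the tree deep enough, we see that these differences are independent on disjoint closed intervals. Continuity extends this to adjacent intervals. So Lemma \ref{HJ} applies. Finally $\cH(u)=\E[V(u)-V'(s,0;t,0)\mid\cL,\cE]$, and Jensen's inequality transfers the exponential moment from $Z^*$ to $S^*$. The sign $-\cH$ is handled by exchanging $\cL$ and $\cL'$.
\end{proof}

Call $\mu$ \emph{tame} if $\E[e^{c_1qS^*}\mid\cE]\le b^2$. This has probability at least $1-1/b$.

For the rest of the section, suppose that Proposition \ref{key} fails along a sequence $\e\downarrow0$. Along it, $\lambda\to\infty$ and we may assume $a\le2a_0$. In particular $c_1$ is absolute. All statements are meant for large $b$, and then for small $\e$ in this sequence.

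\subsection{Regularity of the geodesic}
Let $f=\cL(0,0;1,0)$. Choose measurably a maximizing chain through the endpoints of all copies, and a maximizing path in each block. We call this the \emph{geodesic}.

To work \emph{in the units of} $I\in\cD_n$ means to dilate so that $\cH$ on $I$ has the law of $\cH$. A \emph{square of level $n$} is a square of the lattice $\ell_n\Z^2$. Let $z_I$ be the pair of such squares containing the geodesic at the two ends of $I$. In the units of $I$, let $k_I$ be the value of $k$ for the passage of the geodesic across $I$. Let $\Sigma_I$ be the value of $S^*$ on $I$, after the shear that moves the centers of both squares to the origin. We write $\langle\cdot\rangle_n$ for the expectation averaged over $\cD_n$.

\begin{lemma}\label{regular}
For every $n$, we have $\langle\Sigma_I+k_I\rangle_n\le C$.
\end{lemma}

\begin{proof}
Put $\iota_n=b^{-n}\sum_{I\in\cD_n}\Inf(\cF_I;z_I)$, so that $\iota_0=0$. By \eqref{DV} and Lemma \ref{expmom},
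\[
\langle\Sigma_I\rangle_n\le C(1+\iota_n/q).
\]
Let $J$ be a child of $I$. By \eqref{wander}, $z_J$ lies within $C\sqrt{b(1+\Sigma_I)}$ lattice steps of a point determined by $z_I$. Therefore
\[
\Inf(\cF_J;z_J)\le\Inf(\cF_J;z_I)+\Ent(z_J\mid z_I)\le\Inf(\cF_J;z_I)+Cq+C\log(1+\E\Sigma_I).
\]
The children are independent, so $\sum_J\Inf(\cF_J;z_I)\le\Inf(\cF_I;z_I)$. Averaging gives $\iota_{n+1}\le\iota_n/b+Cq+C\log(1+\iota_n)$. Hence $\iota_n\le Cq$ and $\langle\Sigma_I\rangle_n\le C$.

Next work in the units and the sheared frame of $I$. The value of $\cH-k/2$ for the passage across $I$ is at least $-\Sigma_I-C$. Across the block it is at most $C(1+\Sigma_I)$, by \eqref{wander}. Across a child $J$ we have $\cH\le\Sigma_J+C$. Subadditivity bounds the sum of the values of $k$ over the children. Undoing the shear, whose squared velocity is at most $2k_I+C$, we get
\[
\sum_Jk_J\le C(1+k_I+\Sigma_I)+C\sum_J(1+\Sigma_J).
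\]
Thus $\langle k_J\rangle_{n+1}\le C\langle k_I\rangle_n/b+C$, which proves the lemma.
\end{proof}

\subsection{A lower bound on the variance}
For $I\in\cD_n$, let $W_I(x)$ be the potential of its block at $x$, integrated over the duration of the block. Its covariance is
\[
\Gamma_n(x-x')=\e\lambda^2a^{-2n-2}\,\Gamma\big((x-x')/r_n\big),\qquad r_n=\sqrt\lambda\,\ell_{n+1}.
\]
Let $X_I$ be the position of the geodesic at an independent uniform time in this block. Let $\pi_I^\pm$ be its conditional law given $\cF_I^\pm$. By \eqref{wander}, $\E|X_I|^2\le C$.

\begin{lemma}\label{variance}
For every $n$ and either sign,
\begin{equation}\label{varbound}
b^n\Big\langle\iint\Gamma_n(x-x')\,\pi_I^\pm(\dd x)\,\pi_I^\pm(\dd x')\Big\rangle_n\le C.
\end{equation}
Moreover $\e\lambda^2\to0$ along our sequence.
\end{lemma}

\begin{proof}
Let $v_I$ be the double integral, and put $N_I=\int W_I\,\dd\pi_I^\pm$. Given $\cF_I^\pm$, the variable $N_I$ is centered normal with variance $v_I$. So the $N_I$, $I\in\cD_n$, are orthogonal.

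Let $X=\cH(0,0;1,0)$. Tilting by $e^{\eta N_I-\eta^2v_I/2}$ adds $\eta\,\Gamma_n*\pi_I^\pm$ to $W_I$, uniformly in time. Evaluating the new weight on the old geodesic shows that $\E[X\mid\cF_I^\pm]$ increases by at least $\eta v_I$. This holds for both signs of $\eta$, so differentiation at zero gives $\E[XN_I]=\E v_I=\E N_I^2$. By Bessel's inequality, $\sum_I\E v_I\le\E X^2\le C$.

For fixed $n$ we have $r_n\to\infty$, while the $X_I$ are tight. So \eqref{varbound} gives $\Gamma(0)\limsup\e\lambda^2\le C(4a_0^2/b)^n$. Let $n\to\infty$.
\end{proof}

\subsection{High spikes have polynomial probability}

\begin{lemma}\label{spike}
For each $U>0$ there is an integer $g\ge2$, independent of $b$, such that with probability at least $1-2/b$,
\begin{equation}\label{good}
\P\Big(\inf_{|x|,|y|\le1}\cH(0,x;1,y)\ge U\ \Big|\ \cE\Big)\ge b^{1-g}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: some passage value has rare deviations of order one.} We choose, in this order, absolute constants $\theta$ small, $h$ large and $h_1$ large. Let $m(s,t)$ be the conditional median of $V(s,0;t,0)$ given $\cE$. Call $\mu$ \emph{live} if
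\begin{equation}\label{live}
\P\big(|V(s,0;t,0)-m(s,t)|>\theta\mid\cE\big)\ge b^{-h_1}
\end{equation}
for some endpoints $s<t$ of copies of level $h$. We claim that $\P(\mu\text{ is live})\ge c$.

With probability at least $1-2/b$, both $\cL$ and $\cL'$ have $S^*\le C$. Then only bounded endpoints contribute to $Z$. By \eqref{wander}, all chains used below stay in a disc $\mathbb D$ of absolute radius. Consider the following statements, for both landscapes and for endpoints in $\mathbb D$.
\begin{enumerate}
\item[(a)] Inside each copy of level $h$ we have $|\cH|\le\theta+k/4$. For passages across the whole copy, $|\cH|\le\theta$.
\item[(b)] Inside each block of a copy of level less than $h$ we have $|V|\le\theta+k/4$, after removing the $\cE$-measurable drift.
\item[(c)] If $\mu$ is not live, then $|V(s,x;t,y)-m(s,t)|\le\theta$ for all $s,t$ as in \eqref{live} and all $x,y\in b^{-2h}\Z^2$.
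\end{enumerate}
Each fails with probability $O(1/b)$. For (a), apply Lemma \ref{expmom} to $b^{Ch}$ shears of each copy, and take $h$ with $Ch2^{-h}\le\theta$. For (b), use Lemma \ref{base}, together with $\e\lambda^2\to0$ and $r_n\to\infty$. For (c), use a union bound over $b^{Ch}$ events and take $h_1$ large.

Suppose that all these events hold and that $\mu$ is not live. Consider an interval that begins and ends with whole copies of level $h$. Move the endpoints to the grid in (c), keeping the rest of a maximizing chain fixed, and conversely. By (a) this changes $V$ by at most $5\theta$, since $k$ changes by $O(B^hb^{-2h})$. So $|V-m(s,t)|\le6\theta$ on such an interval.

Any interval consists of at most one interval of this kind and at most four pieces covered by (a) or (b). Use maximizing chains for upper bounds and straight lines for lower bounds. We find that $V(u)$ is within $10\theta+k(u)/4$ of a number that depends only on $s,t$ and $\cE$. The same number works for $V'$, so $Z\le20\theta$. Since $\E Z^2\le C$, it follows that
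\[
1=\E Z\le20\theta+C\big(\P(\mu\text{ is live})+C/b\big)^{1/2}.
\]
The choice $\theta=1/40$ proves the claim.

\emph{Step 2: convexity makes the deviations large.} Suppose \eqref{live} holds, and let $\psi$ be the function in \eqref{ehr} for $V(s,0;t,0)$. Put $t_1=2\sqrt{h_1q}$. Since $|\psi(t)-\psi(0)|\le\psi(|t|)-\psi(0)$ and $\P(|N|>t_1)<b^{-h_1}$, we have $\psi(t_1)\ge\psi(0)+\theta$. Hence $\psi(jt_1)\ge\psi(0)+j\theta$ for $j\ge1$. So the variable exceeds its median by $j\theta$ with conditional probability at least $\frac14b^{-4j^2h_1}$.

With probability at least $1-2/b$, the medium $\mu$ is tame and some copy of level one inside $[1/3,2/3]$ is live. In that case there are $s'<t'$ in $[1/3,2/3]$ such that
\[
\P\big(\cH(s',0;t',0)\ge j\theta/a-C\mid\cE\big)\ge\tfrac14b^{-4j^2h_1}.
\]
By tameness, each of $\inf_{|x|\le1}\cH(0,x;s',0)$ and $\inf_{|y|\le1}\cH(t',0;1,y)$ is at least $-C$ with conditional probability at least $1/2$. These three events are conditionally independent. On their intersection, \eqref{comp} and \eqref{defect} give $\cH(0,x;1,y)\ge j\theta/a-C$ for $|x|,|y|\le1$. Choose $j$, and then $g$, large.
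\end{proof}

\subsection{The geodesic passes through atypical points}
Let $U$ be an absolute constant, to be chosen in Lemma \ref{junction}. Let $g$ be given by Lemma \ref{spike}, and put $\alpha=a^{-g}$. Fix $I\in\cD_n$ and work in its units. Let $\cO$ be generated by $\cE$, $\cF_I^-$ and $\cF_I^+$.

Let $J\subset I$ be a copy of level $n+g$, and let $P,Q$ be squares of levels $n$ and $n+g$. Let $F_J^-(P,Q)$ be the supremum of the weights of chains that start from $(0,0)$, are in $P$ when $I$ begins, and end in $Q$ when $J$ begins. Define $F_J^+(P,Q)$ symmetrically, for chains from $Q$ at the end of $J$, through $P$ at the end of $I$, to $(1,0)$. Put
\[
D_J^\pm=F_J^\pm-\E[F_J^\pm\mid\cO],
\]
with the value zero if there is no such chain. Drifts cancel here too, so $D_J^\pm(P,Q)$ is $\cF_J^\pm$-measurable.

We claim that for $0<\theta\le c_g$,
\begin{equation}\label{subg}
\E\big[e^{\theta qD_J^\pm(P,Q)}\mid\cF_I^\pm\big]\le Ce^{C_g\theta^2q}.
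\end{equation}
Consider the sign $-$. If $I$ and $J$ begin together, then $D_J^-=0$. Otherwise their starting times differ by at least $B^{-g}$. Let $\Xi$ be the supremum of $|\cH|$ from $P$ to $Q$ between these times. Then $F_J^-$ is within $\Xi$ of an $\cO$-measurable number. Also $\Xi$ is at most $C$ plus the maximum of $b^{Cg}$ sheared versions of $S^*$ on $I$.

If $\mu_I$ is tame, Lemma \ref{conc} therefore applies conditionally on $\cO$, after subtracting that number and dividing by $C_g$. In any case $|D_J^-|\le\Xi+\E[\Xi\mid\cE]$. By the Cauchy--Schwarz inequality and Lemma \ref{expmom}, the media that are not tame contribute at most $b^{-1/2+C_g\theta}\le1$. This proves \eqref{subg}.

Let $\hat D_J^\pm$ be the value of $D_J^\pm$ at the squares visited by the geodesic.

\begin{lemma}\label{junction}
For a suitable absolute constant $U$ and every $n$, we have $\langle\hat D_J^-+\hat D_J^+\rangle_{n+g}\ge\alpha$.
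\end{lemma}

\begin{proof}
Let $\bar k(Q,Q')$ be the supremum of $k$ over passages across $J$ from $Q$ to $Q'$. Define
\[
m_J=\bar V(J)+\sup_{P,Q,P',Q'}\Big\{\E\big[F_J^-(P,Q)+F_J^+(P',Q')\mid\cO\big]-\tfrac12\bar k(Q,Q')\Big\}.
\]
Cutting the geodesic at the two ends of $J$ gives
\begin{equation}\label{upper}
f\le m_J+\hat D_J^-+\hat D_J^++C\alpha(1+\Sigma_J+k_J).
\end{equation}

We now bound $f$ from below. Let $Y_J$ be the infimum of $\cH$ over passages across $J$ from $Q$ to $Q'$. Its conditional law given $\cO$ does not depend on the squares, and
\[
f\ge F_J^-+F_J^++\bar V(J)+Y_J-\bar k/2.
\]
In particular $m_J$ is finite. For each $J$, choose $\cO$-measurable squares that give a value $m_J'\ge m_J-\alpha$ in its definition. With these squares,
\[
f\ge G:=\max_J\big(m_J'+D_J^-+D_J^++Y_J\big).
\]
The maximum has $b^g$ terms. The bound by $\Xi$ above and Lemma \ref{expmom} therefore give
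\[
\E\Var(G\mid\cO)\le\E\max_J|D_J^-+D_J^++Y_J|^2\le C_g.
\]

Call $J$ \emph{good} if its medium satisfies \eqref{good}. For each good $J$, using extra randomness if needed, choose an event $E_J\subset\{Y_J\ge U\alpha\}$ of conditional probability exactly $p=b^{1-g}$. Given $\cO$, these events are independent, and $E_J$ is independent of $D_J^\pm$. Hence
\[
\E[G\mid\cO]+p^{-1}\operatorname{Cov}(G,\mathbf 1_{E_J}\mid\cO)\ge m_J'+U\alpha.
\]
The sum of the covariance terms over good $J$, divided by $b^g$, is at most $(\Var(G\mid\cO)/b)^{1/2}$. For the other $J$ we use $\E[G\mid\cO]\ge m_J'+\E[Y_J\mid\cO]$. Each $J$ is good with probability at least $1-2/b$. So, for large $b$,
\[
b^{-g}\sum_{J\subset I}\E[f-m_J]\ge(U-1)\alpha-C_{U}b^{-1/2}\ge(U-2)\alpha.
\]
Average over $I$, and compare with \eqref{upper} and Lemma \ref{regular}. We obtain $\langle\hat D_J^-+\hat D_J^+\rangle_{n+g}\ge(U-C)\alpha$, where $C$ depends on neither $U$ nor $g$. Take $U=C+1$.
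\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Now $g$ is an absolute constant. Let $j\ge1$ and $n=jg$. For $J\in\cD_n$, let $I_0\supset I_1\supset\dots\supset I_j=J$ be its ancestors of levels $0,g,\dots,jg$. By Lemma \ref{junction}, for one of the two signs,
\[
\Big\langle\sum_{i=1}^j\hat D_{I_i}^\pm\Big\rangle_n\ge\frac{j\alpha}2,
\]
where each term is measured in the units of $I_{i-1}$. The two cases are treated alike, and we take the sign $-$.

Let $Q_i$ be the square of level $ig$ that contains the geodesic when $I_i$ begins. Put $\mathbf Q=(Q_0,\dots,Q_j)$. For deterministic squares $P_i$, successive conditioning in \eqref{subg} gives
\[
\log\E\exp\Big(\theta q\sum_{i=1}^jD_{I_i}^-(P_{i-1},P_i)\Big)\le j(C+C\theta^2q).
\]
Apply \eqref{DV} with a small absolute $\theta$. For some absolute $\delta>0$, we get
\begin{equation}\label{info}
b^{-n}\sum_{J\in\cD_n}\Inf(\cF_J^-;\mathbf Q)\ge j(\delta q-C).
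\end{equation}

Let $Q_*$ be the square of level $n$ containing $X_J$. By \eqref{wander}, $Q_i$ lies within distance $C\ell_{ig}(1+\Sigma_{I_i}+k_{I_i})^{1/2}$ of $Q_*$. By Lemma \ref{regular}, the average over $J$ of $\Ent(\mathbf Q\mid Q_*)$ is thus at most $Cj$. So \eqref{info} also holds with $Q_*$ in place of $\mathbf Q$. Since space has dimension two,
\[
\Ent(Q_*)\le2\log(1/\ell_n)+C=n\log(aB)+C.
\]
Jensen's inequality, with the sum over squares of level $n$, now yields
\[
\Big\langle\sum_Q\pi_J^-(Q)^2\Big\rangle_n\ge\exp\Big(-b^{-n}\sum_J\Ent(Q_*\mid\cF_J^-)\Big)\ge(aB)^{-n}\big(cb^\delta\big)^j.
\]

The ratio $\ell_n/r_n=\sqrt{aB/\lambda}$ tends to zero, uniformly in $n$. So for small $\e$ we have $\Gamma_n(x-x')\ge\Gamma_n(0)/2$ when $x,x'$ lie in the same square. Also $\Gamma_n\ge0$ everywhere. By \eqref{varbound} and $B\le2b$,
\[
C\ge\e\lambda^2\,\Gamma(0)\,\big[(2a^3)^{-g}\,c\,b^\delta\big]^j.
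\]
For large $b$ the bracket exceeds one. Keeping $\e$ fixed and letting $j\to\infty$ gives a contradiction.
\end{proof}

\section{From the fixed point to a self-similar landscape}\label{sec:main}

From now on $b$ is fixed, and constants may depend on $b$ and on the fixed point.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Pi$ be a limit point of $\Pi_\e$ as $\e\downarrow0$. By continuity $T_0\Pi=\Pi$, and by Proposition \ref{key}, $\mathfrak s(\Pi)>0$. Put $a=a(\Pi)$ and $\chi=\log a/\log b>0$.

For each unit interval $[i,i+1]$, $i\in\Z$, independently sample a medium from $\Pi$ and a landscape from that medium. Let $\cL$ be their concatenation. For the moment define $\cE$, $\bar V$ and $\cH$ as in Section \ref{sec:non}. There are now no blocks, and the copies are the $b$-adic intervals.

\emph{Properties (i)--(iii).} On a run of consecutive copies of level $n$, the field $\cH$ is a fixed function of their independent, identically distributed pairs. Up to dilation, this function does not depend on $n$. This proves (iii), since $\sqrt{ab}=b^\xi$. It also proves (i) for $b$-adic times. By Lemma \ref{compact}, $\cH$ is continuous, so (i) holds for all times. Property (ii) holds in every medium.

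\emph{Property (v).} Let $\mu$ be the medium on $[0,1]$. By \eqref{approx}, it is a limit of elementary media of norm at most some $R<\infty$. We may assume $r>3$, by enlarging $M$. In an elementary medium, the optimal weights of paths confined to the $r/3$-neighborhoods of $A_1$ and of $A_2$ are independent.

Suppose that \eqref{holder} holds with parameter $r'$. If an optimal path between points of $A_i$ reaches distance $d$ from the straight line, then \eqref{excess} gives
\[
d^2\le C_R\big(r'+\log(2+2\rho+d)\big).
\]
So the confined and unconfined weights agree, except with probability $M(1+\rho)e^{-r^2/M}$, where $M$ depends only on $R$. This gives the bound in (v) for the approximating media, after tripling $M$. It passes to $\mu$, because total variation distance is weakly lower semicontinuous.

In particular $\mu$ is mixing under spatial translations, and so are independent products of such media. Hence the media of the unit intervals generate the invariant $\sigma$-field, up to null sets. By the ergodic theorem, $\bar V$ is the spatial average in \eqref{defH}.

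\emph{Property (iv).} Suppose that $\cH(0,0;t,0)=0$ almost surely for some $t$. By (i)--(iii), $V$ is constant in space on every interval of length $tb^{-n}$. By \eqref{comp} and continuity, the same is true on all intervals. So $\cH=0$.

Every medium $\mu_I$ has mean zero across its whole interval, so its own $V$ vanishes there. Then all the drifts in the construction are zero. So $V=0$ on every $b$-adic interval, and hence everywhere. This contradicts $\mathfrak s(\Pi)>0$.

Thus $\E Z>0$, and Lemma \ref{expmom} applies with $\e=0$:
\begin{equation}\label{final}
\E e^{c_2S^*}<\infty\quad\text{for some }c_2>0.
\end{equation}
The function $t^{-2\chi}\E\,\cH(0,0;t,0)^2$ is therefore positive, continuous and invariant under $t\mapsto bt$. This proves (iv).

\emph{The bound $\chi\le1/2$.} Condition on the media of level $n$, and resample the landscape in one $I\in\cD_n$. The value $f$ drops by at most $|\cH(u_I)|+|\cH'(u_I)|$. Here $u_I$ is the passage of the old geodesic across $I$, and $\cH'$ is the resampled field.

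Let $S^*(z)$ denote the value of $S^*$ after the lattice shear $z\in\Z^4$. By \eqref{final}, $\sup_z[S^*(z)-C\log(2+|z|)]$ is square integrable. Apply this in the units of $I$, and locate $u_I$ by \eqref{wander}. The drop then has $L^2$ norm at most $Cna^{-n}$. The conditional Efron--Stein inequality gives
\[
0<\E\,\cH(0,0;1,0)^2\le Cn^2b^na^{-2n}\quad\text{for all }n\ge1.
\]
Hence $a^2\le b$.
\end{proof}

\section{Upper tail estimates}\label{sec:tail}

\begin{proof}[Proof of Theorem \ref{tail}]
Work in the units of level $n$, so that there are $b^n$ copies of duration one. Let
\[
G=\max\sum_{i=1}^{b^n}\Big[\cH(i-1,x_{i-1};i,x_i)-\tfrac12|x_i-x_{i-1}|^2\Big],
\]
where the maximum is over chains from $0$ to $0$. Then $a^nX=G-\E[G\mid\cE]$, and $\E[G\mid\cE]\ge0$ by \eqref{defect}.

Let $z_i\in\Z^2$ be nearest to $x_i$. The $i$th term is at most $S_i^*(z_{i-1})+C-c|z_i-z_{i-1}|^2$, where $S_i^*(z)$ is the size of the $i$th copy after translation by $z$. Summing over all lattice chains gives
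\begin{equation}\label{chains}
\E[e^{c_2G}\mid\cE]\le\prod_{i=1}^{b^n}C\,\E[e^{c_2S_i^*}\mid\cE].
\end{equation}
By independence and \eqref{final}, $\log\E e^{c_2a^nX}\le Cb^n$ for all $n$. So $\log\E e^{pX}\le Cp^{1/\chi}$ for $p\ge1$. Markov's inequality, with $p$ a small multiple of $r^{\chi/(1-\chi)}$, gives $\P(X>r)\le\exp(-cr^{1/(1-\chi)})$.

For the other direction, choose $M$ such that, with positive probability, $\E[e^{c_2S^*}\mid\cE]\le M$ and $X$ is conditionally non-degenerate. If all $b^n$ copies have this property, \eqref{chains} gives $\E[G\mid\cE]\le C_Mb^n$.

A non-constant function $\psi$ as in \eqref{ehr} is unbounded above. So, independently and with a fixed positive probability, each copy has the property above and also satisfies $\cH(i-1,0;i,0)>C_M+1$. If all of them do, the constant chain gives $a^nX>b^n$. Thus
\[
\P\big(X>(b/a)^n\big)\ge e^{-Cb^n}.
\]
Since $b/a=b^{1-\chi}$, this yields $\P(X>r)\ge\exp(-Cr^{1/(1-\chi)})$ for $r\ge1$. Finally, use $\E e^{pX}\ge e^{pr}\P(X>r)$, with $r$ a small multiple of $p^{(1-\chi)/\chi}$.
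\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{det}]
Put $\tau=t-s$. By \eqref{excess}, passing at distance $d$ from the straight line costs at least $2d^2/\tau$. The two values of $V$ contribute at most
\[
C\Lambda_0\tau^{\kappa/2}\big((1+|x|+|y|)^{3/2}+d^{3/2}\big).
\]
This bounds the maximizers. Optimizing over $d$, and using the straight line for the lower bound, also bounds $\Lambda$ for a concatenation.

Let $u$ range over a compact set, and move $(s,x)$ by at most $\delta^3$. Apply \eqref{comp} at time $s+\delta$. Since the relevant $z$ are bounded, $\cL$ changes by $O(\delta^{\kappa/2}+\delta)$. The other endpoint is treated alike. This gives equicontinuity, and in particular the suprema defining a concatenation are attained. Boundedness of the maximizers lets \eqref{comp} pass to limits, which proves compactness.

Finally, take a sequence of concatenations whose pieces converge. Any limit point satisfies \eqref{comp} and agrees with the limiting pieces on their intervals. It is therefore their concatenation.
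\end{proof}

\begin{proof}[Proof of Lemma \ref{base}]
Put $W_{s,t}=W(t,\cdot)-W(s,\cdot)$. For $\gamma\in H^1$, the integral in \eqref{gauss} is defined by parts, as
\[
W_{s,t}(\gamma(t))-\int_s^t\dot\gamma(r)\cdot\nabla W_{s,r}(\gamma(r))\,\dd r.
\]
It is additive in time and linear in $W$. By Gaussian continuity estimates and stationarity, there is a finite random $M$ with
\[
|W_{s,t}(x)|+|\nabla W_{s,t}(x)|\le M(t-s)^{1/3}(1+|x|)^{1/2}.
\]
For a path of length $l$ starting at $x$, the integral is thus at most $M(t-s)^{1/3}(1+|x|+l)^{3/2}$ in absolute value. Moreover $l\le|y-x|+(\int|\dot\gamma|^2-k(u))^{1/2}$. Young's inequality gives $\Lambda<\infty$, and weak compactness in $H^1$ gives a maximizer.

The composition law, independence and invariance under orthogonal maps are immediate. Shear invariance holds because $\int_0^tW(\dd r,x+z+vr)$ has the same law as $W(t,x)$.

For times in $I$, Brownian scaling lets us replace $M(t-s)^{1/3}$ by $M_I|I|^{1/2}$. Here $M_I$ has all moments, and its law does not depend on $I$. Since $l^2\le\int|\dot\gamma|^2$, the integral is at most
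\[
\tfrac14\int|\dot\gamma|^2+|I|^{1/2}\Big(\tfrac14|x|^2+C(1+M_I^4)\Big)
\]
in absolute value. Apply this to a maximizer for the upper bound on $V$, and to the straight line for the lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31 (2018). arXiv:1708.02134.

\bibitem{2DKPZ} Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie and N. Zygouras. The Critical 2D KPZ Process. arXiv:2610.31614.

\bibitem{BCT} Q. Berger, F. Caravenna and N. Turchi. Strong disorder for stochastic heat flow and 2D directed polymers. arXiv:2508.02478.

\bibitem{BN} Q. Berger and S. Nakajima. Sharp behavior of the free energy for the two-dimensional directed polymer model. arXiv:2605.30707.

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233 (2023).

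\bibitem{CQR} I. Corwin, J. Quastel and D. Remenik. Renormalization fixed point of the KPZ universality class. \emph{J. Stat. Phys.} 160 (2015). arXiv:1103.3422.

\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem{Ehr} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53 (1983).

\bibitem{EMR} M. Escobedo, S. Mischler and M. Rodriguez Ricard. On self-similarity and stationary problem for fragmentation and coagulation models. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005).

\bibitem{FS} R. L. Frank and R. Seiringer. Large particle number asymptotics for point-interacting bosons in the plane. arXiv:2611.06669.

\bibitem{GN} S. Ganguly and K. Nam. Sharp moment and upper tail asymptotics for the critical 2d Stochastic Heat Flow. arXiv:2507.22029.

\bibitem{GQT} Y. Gu, J. Quastel and L.-C. Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2 (2021).

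\bibitem{HM} B. Hambly and J. B. Martin. Heavy tails in last-passage percolation. \emph{Probab. Theory Related Fields} 137 (2007).

\bibitem{HJ} J. Hoffmann-J{\o}rgensen. Sums of independent Banach space valued random variables. \emph{Studia Math.} 52 (1974).

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986).

\bibitem{KO} J. Kelling and G. \'Odor. Extremely large-scale simulation of a Kardar--Parisi--Zhang model using graphics cards. \emph{Phys. Rev. E} 84 (2011).

\bibitem{LW} X.-M. Li and T.-C. Wang. Near-optimal bounds for the critical 2d SHF and the delta-Bose gas. arXiv:2611.03191.

\bibitem{LX} Z. Liu and Z. Xie. Moments comparison inequalities for critical 2d Stochastic Heat Flow, polymers and GMC. arXiv:2609.12820.

\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).

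\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).

\bibitem{PV} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018).

\bibitem{WA} J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} 60 (1990).

\end{thebibliography}

\end{document}
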